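\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pa}{\operatorname{par}}
\newcommand{\Opt}{\operatorname{Opt}}
\newcommand{\var}[1]{\lVert #1\rVert_{\mathrm{var}}}

\title{Deterministic Nearly-Linear-Time Equilibrium Computation\\
for Extensive-Form Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order methods find $\e$-equilibria of extensive-form games in a number of
iterations proportional to $1/\e$. Every iteration traverses the game tree, and
even with an optimal distance-generating function the iteration bound grows
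polynomially with the size $N$ of the tree. We remove this second factor from the
running time. For every perfect-recall game with a fixed number of players, of any
depth and any branching factor, we compute an $\e$-coarse correlated equilibrium
deterministically in $\tilde O(N/\e)$ arithmetic operations. In two-player
zero-sum games we obtain a Nash equilibrium within the same bound. When each
player's payoffs have one sign, both guarantees hold with relative error. We also
compute an $\e$-extensive-form correlated equilibrium in $\tilde O(N/\e)$
operations whenever the depth and the number of actions per information set are
polylogarithmic.

All three results come from one algorithm, which simulates polynomially many
rounds of a regret-based procedure and refreshes each leaf on its own schedule. A
damping term acting at all dyadic scales pays for the errors caused by stale
information, however the schedules interleave.
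\end{abstract}

\section{Introduction}

Extensive-form games (EFGs) are the standard model of sequential play under
imperfect information. Their trees are so large that the dependence of an
algorithm on the number $N$ of nodes matters at least as much as its dependence on
the accuracy $\e$. For zero-sum matrix games, first-order methods (FOMs) are good
in both respects: with the entropy as the distance-generating function (DGF), they
take $\tilde O(N/\e)$ operations. Much of the theory of EFG solving has tried to
carry this guarantee over to sequential games.

Kroer, Waugh, K{\i}l{\i}n\c{c}-Karzan and Sandholm~\cite{KWKS} made an important
step. By reweighting the dilated entropy DGF, they made the iteration bound
logarithmic in a player's own branching factor. Their bound remains polynomial in
the number of information sets that a pure strategy can reach. Later work lowered
the game-dependent factor to $\ln|\mathcal V|$, where $\mathcal V$ is the set of
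reduced pure strategies, and showed that no DGF does better in the standard
analysis~\cite{FKF,SFRJF}. On ordinary trees $\ln|\mathcal V|$ is of order
$\sqrt N$, which gives running time $N^{3/2}/\e$. Sampling methods avoid this
factor, but they are randomized and need order $1/\e^2$ samples.

In this paper we obtain nearly linear dependence on $N$ and the $1/\e$ rate
together. We use no randomness and no zero-sum assumption. Our results are the
following.
\begin{itemize}
\item A coarse correlated equilibrium (CCE) of any $k$-player game can be computed
to accuracy $\e$ in $N\poly(k,\log(N/\e))/\e$ operations
(Theorem~\ref{th:cce}). The shape of the tree does not enter the bound.
\item In a two-player zero-sum game with payoffs in $[0,1]$ and value $\Opt$, a
strategy pair with saddle-point residual at most $\e\Opt+\delta$ can be computed
in $N\poly(\log(N/\delta))/\e$ operations (Theorem~\ref{th:nash}). The cost of the
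additive part $\delta$ is only polylogarithmic.
\item An $\e$-extensive-form correlated equilibrium (EFCE) of a game with depth
$H$, at most $m$ actions per information set and any number of players can be
computed in $N\poly(H,m,\log(N/\e))/\e$ operations (Theorem~\ref{th:efce}).
\end{itemize}

The algorithm gives up full traversals. It splits the players' regrets into terms,
a few for each leaf, and re-evaluates a term only when its accumulated influence
is large or its inputs have moved. The difficulty is to keep the $1/\e$ rate. The
usual proofs of this rate cancel the prediction error of each step against the
squared movement in that step. Here a variable may take many small steps between
two evaluations of a term that reads it, and the sum of its squared steps can be
far smaller than its squared displacement. We design an update whose gain
dominates the sum of squared displacements along \emph{every} partition of time.
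The same inequality then bounds both the regret and the number of evaluations.

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:problem}
defines the equilibrium problems. Section~\ref{sec:setup} introduces regret
systems and our algorithm for them. Section~\ref{sec:treeplexes} rebalances
treeplexes so that depth and branching become irrelevant.
Section~\ref{sec:main} states and proves the main technical theorem.
Section~\ref{sec:efg} applies it to EFGs and compares the resulting bounds with
earlier ones. Section~\ref{sec:conclusions} discusses limitations and open
problems.

\section{Related work}\label{sec:related}

Hoda et al.~\cite{Hoda} introduced dilated DGFs for the sequence form. Their
constants were improved in~\cite{KWKS} and~\cite{FKS21}. The dependence on
$\ln|\mathcal V|$ first came from kernelized multiplicative weights~\cite{FLLK}.
Fan, Kroer and Farina~\cite{FKF} recovered it from the unweighted dilated entropy
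and obtained the rate $O(k\log|\mathcal V|\log T/T)$ for CCE after $T$ iterations.
Soleymani et al.~\cite{SFRJF} proved that this dependence is optimal for
adversarial online learning on every treeplex. Liu, Farina and
Ozdaglar~\cite{LFO} recently obtained self-play regret that does not grow with
$T$. All of these methods compute full gradients in every iteration.

Counterfactual regret minimization (CFR)~\cite{CFR} has several variants that
avoid full traversals. These include Monte Carlo CFR~\cite{MCCFR} and
Lazy-CFR~\cite{Lazy}. The latter postpones updates at rarely reached information
sets and is the closest predecessor of our scheduling. Trajectory sampling with
balanced learning rates needs a number of episodes that is linear in the number of
sequences, up to logarithms and powers of the depth~\cite{BJMY,Fiegel}. The
guarantees in this group scale as $1/\e^2$.

EFCE is due to von Stengel and Forges~\cite{vSF}. Farina et al.~\cite{FCMG} gave
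regret dynamics for it, based on fixed points of trigger deviations. Faster rates
followed~\cite{AFKCS,AFS}, reaching $O(\log T/T)$ with factors polynomial in the
number of sequences, as did sample bounds of order $1/\e^2$~\cite{BJMSY}. Our EFCE
result uses the fixed point of~\cite{FCMG} and, like~\cite{AFKCS}, controls its
stability through the Markov chain tree theorem.

Running time $\tilde O(N/\e)$ was known for particular structures, such as
box-simplex games~\cite{Sherman} and, with relative error and randomization,
packing programs~\cite{AZO}. Young~\cite{Young} used deterministic lazy updates
for packing and covering at rate $1/\e^2$. For matrix games, variance reduction is
faster on dense inputs~\cite{CJST}, and $\tilde O(\e^{-2/3})$ matrix-vector
products suffice~\cite{KOS}. We do not improve these two results.

Several ingredients of our proof are standard: Blackwell's
condition~\cite{Blackwell}, the local regret decomposition of~\cite{CFR}, the
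cancellation of prediction errors against squared movement~\cite{SALS}, its
combination with a logarithmic barrier~\cite{LRL}, heavy paths~\cite{ST}, and the
dyadic chaining of Rademacher and Menshov. To our knowledge, the multiscale update
and the asynchronous analysis built on it are new.

\section{Problem setup}\label{sec:problem}

We are given the tree of a $k$-player EFG with perfect recall and $N$ nodes. After
contracting forced moves, every information set $j$ has at least two actions. A
\emph{sequence} is either empty or a pair $ja$ of an information set and one of
its actions. We write $\pa(j)$ for the acting player's last sequence before $j$,
and $\preceq$ for precedence among one player's sequences and information sets. In
the sequence form~\cite{vS}, a player's strategies form the \emph{treeplex}
\[
\Big\{x\ge0:\ x_\emptyset=1,\quad \sum_a x_{ja}=x_{\pa(j)}\ \text{ for all } j\Big\}.
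\]
We use a single vector $x$ for a whole profile. For a leaf $z$, let $c_z$ be the
product of the chance probabilities above it, $\sigma_i(z)$ the last sequence of
player $i$ above it, and $u_i(z)\in[-1,1]$ that player's payoff. Then
\begin{equation}\label{eq:payoff}
u_i(x)=\sum_z A_{i,z}(x)\,x_{\sigma_i(z)},\qquad
A_{i,z}(x):=c_z\,u_i(z)\prod_{i'\ne i}x_{\sigma_{i'}(z)} .
\end{equation}

A list of profiles $x^1,\dots,x^T$ defines a \emph{mixture}: draw $t$ uniformly,
and draw the players' pure strategies independently according to $x^t$. The
mixture is an \emph{$\e$-CCE} if no player gains more than $\e$ by switching to a
fixed strategy. For EFCE, a mediator draws a pure profile from the mixture and
reveals each recommended action when its information set is reached. A player who
disobeys receives no further recommendations. The mixture is an \emph{$\e$-EFCE}
if no player gains more than $\e$ by any policy of disobedience.

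The two-player zero-sum case is the problem
$\Opt=\min_x\max_y\langle x,Ay\rangle$ over two treeplexes. There we measure a
pair by its residual
\[
\e_{\rm sad}(\bar x,\bar y):=\max_y\langle\bar x,Ay\rangle-\min_x\langle x,A\bar y\rangle .
\]

\subsection{Basic notation}
An \emph{operation} is an exact arithmetic operation, comparison, rounding or
logarithm on real numbers. The notation $\tilde O$ hides powers of $\log(N/\e)$,
and $[x]_+=\max\{x,0\}$. Intervals $(a,b]$ of rounds consist of integers. The
\emph{2-variation} of a finite real sequence $\ell$ is the seminorm
\[
\var{\ell}:=\max_{n_0<n_1<\dots<n_R}
\Big(\sum_{r=1}^{R}(\ell_{n_r}-\ell_{n_{r-1}})^2\Big)^{1/2}.
\]
Reindexing a sequence by a nondecreasing map does not increase its 2-variation.

\section{Optimization setup}\label{sec:setup}

A \emph{positive expression} is a formula built from variables and positive
constants by addition, multiplication and division. Constants have \emph{degree}
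$0$ and variables have degree $1$. The degree of a sum is the larger of the two
degrees, and the degree of a product or quotient is their sum. For example,
$p_1/(p_1+p_2)$ has degree $2$.

\begin{definition}
A \emph{regret system} of order $D\ge1$ has a finite set of \emph{accounts}
$\alpha$, each with a \emph{price} $p_\alpha>0$, and a finite set $E$ of
\emph{terms}. A term $e$ has a \emph{scope} $S_e$ of at most $D$ accounts, an
\emph{owner} $o(e)\in S_e$, and a function $g_e(p)\in[-1,1]$. Either $g_e$ or
$-g_e$ is a positive expression of degree at most $D$ in the prices of $S_e$.
Writing
\[
G_\alpha(p):=\sum_{e:\,o(e)=\alpha}g_e(p),\qquad
M_\alpha(p):=\sum_{e:\,o(e)=\alpha}|g_e(p)|,
\]
we require Blackwell's condition
\begin{equation}\label{eq:blackwell}
\sum_\alpha p_\alpha G_\alpha(p)\le0\qquad\text{for all }p>0 .
\end{equation}
\end{definition}

In a game, an account is a local deviation, the prices determine the strategies,
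$G_\alpha$ is an instantaneous regret, and each term comes from one leaf. We seek
prices $p^1,\dots,p^T$ for which each $\sum_tG_\alpha(p^t)$ is, up to a small
additive error, at most a $\theta$ fraction of $\sum_tM_\alpha(p^t)$.

Let $w_\alpha$ be the number of scopes containing $\alpha$, and let
$W=\sum_\alpha w_\alpha$. Then $|E|\le W\le D|E|$. Accounts with $w_\alpha=0$ keep
price $1$ and are ignored. We write $\xi_\alpha=\ln p_\alpha$, and all gradients
are taken with respect to $\xi$. The Euclidean norm of the coordinates in $S_e$ is
denoted by $\|\cdot\|_e$.

\subsection{An asynchronous algorithm for regret systems}

The inputs are $\theta\in(0,1/2]$ and an integer $T\ge2$. Set
\[
L=\lfloor\log_2T\rfloor+1,\qquad \kappa=\frac1{32D^2},\qquad
\gamma=\frac{\kappa}{L^2},\qquad
\eta=\frac{\gamma}{2^{11}LD^2}=\frac1{2^{16}D^4L^3}.
\]
Let $f_e=g_e-\theta|g_e|$. This is a constant multiple of $g_e$, and
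$0<|f_e|\le\frac32|g_e|$. We abbreviate $f_e^t=f_e(p^t)$ and start from
$p^0=\mathbf 1$.

\paragraph{Terms.}
Each term $e$ divides $(0,T]$ into consecutive \emph{epochs} $(a,b]$. When an
epoch starts at $a$, it receives the \emph{deadline}
\begin{equation}\label{eq:deadline}
\min\Big\{T,\ a+\Big\lceil\frac1{p^a_{o(e)}|f_e^a|}\Big\rceil\Big\}.
\end{equation}
It may end earlier. For $t\in(a,b]$ define the quadratic model
\[
\tilde f_e^t:=f_e^a+\langle\nabla f_e^a,\xi^t-\xi^a\rangle
+2D^2|f_e^a|\,\|\xi^t-\xi^a\|_e^2 .
\]
The \emph{correction} of the epoch is $c=\sum_{t\in(a,b]}(\tilde f_e^t-f_e^a)$. In
each round $t\in(a,b]$ the term \emph{books} an amount $\hat f_e^t$ to its owner.
This amount is the stale value $f_e^a$, except that in round $a+1$ the correction
of the previous epoch, if there is one, is added to it.

\paragraph{Accounts.}
An account $\alpha$ is updated only in certain rounds $0=t_0<t_1<\cdots$, its
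\emph{ticks}. It starts with \emph{slack} $s_0=1$, with $\ell_0=d_0=0$, and with
an \emph{anchor} equal to $0$. Let $n(r)=2^r\lfloor(n-1)/2^r\rfloor$ be the
largest multiple of $2^r$ below $n$. Tick $n\ge1$ computes
\begin{equation}\label{eq:tick}
\begin{aligned}
\Delta_n&=\sum_{t\in(t_{n-1},t_n]}\ \sum_{e:\,o(e)=\alpha}\hat f_e^t,
& s_n&=\max\Big\{1,\ s_{n-1}-\frac{\eta\Delta_n}{w_\alpha}\Big\},
\qquad \ell_n=-\ln s_n,\\
d_n&=\sum_{r=0}^{L-1}(\ell_n-\ell_{n(r)}),
& p_\alpha^t&=\frac{1+\gamma d_n}{s_n}\quad\text{for all }t\in(t_{n-1},t_n].
\end{aligned}
\end{equation}
If $\ell_n$ differs from the anchor by more than $\kappa$, the account moves its
anchor to $\ell_n$ and raises an \emph{alarm}.

The factor $1/s_n$ is the price given by a logarithmic barrier, and $d_n$ is the
multiscale damping term. Note that a tick sets the price for rounds that have
already passed. There is no circularity, because the bookings in those rounds were
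fixed earlier.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1.} Start an epoch of every term at $0$. Repeat the following
until round $T$ has been processed.
\begin{enumerate}
\item Let $t$ be the earliest deadline of a current epoch. Mark the terms with
this deadline as \emph{due}.
\item While the scope of a due term contains an account $\alpha$ that has not
ticked in round $t$, tick $\alpha$. If it raises an alarm, mark every term whose
scope contains $\alpha$ as due.
\item End the epoch of every due term at $t$ and compute its correction. If $t<T$,
start its next epoch. Clear the marks.
\end{enumerate}
Output the list of ticks and their prices.
\end{minipage}}
\end{center}

Every account in $S_e$ ticks at the end of every epoch of $e$, so all prices
needed in step~3 are known. All accounts tick in round $T$, so the output
determines $p^1,\dots,p^T$.

\section{Treeplexes}\label{sec:treeplexes}

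In the usual behavioral coordinates, $x_\sigma$ depends on the weights of all
actions at all information sets before $\sigma$. This would make the order $D$
grow with the depth and the branching factor. We therefore use a different
parametrization. Fix a player, and let $\lambda=\lfloor\log_2N\rfloor+1$.

The player's information sets form a forest. Join each information set that has
children to a child with the most descendants. This partitions the forest into
\emph{heavy paths}. The number of descendants at least halves whenever we step off
a heavy path, so the way from a root to any information set meets at most
$\lambda$ of them. A path has \emph{level} $r$ if it is the $r$-th one met.

Let $P=(j_1,\dots,j_n)$ be a heavy path, and put $\pa(P)=\pa(j_1)$. The sequences
$\pa(j_2),\dots,\pa(j_n)$ are \emph{continuing}. All other sequences at
$j_1,\dots,j_n$ are \emph{exits}, and we list them in the order of their
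information sets. To each sequence $\sigma$ of $P$ we attach a set $I_\sigma$ of
exits. If $\sigma$ is an exit, then $I_\sigma=\{\sigma\}$. If $\sigma=\pa(j_r)$ is
continuing, then $I_\sigma$ consists of the exits at $j_r,\dots,j_n$. In both
cases $I_\sigma$ is a nonempty proper subset of the list, and it is a singleton or
a suffix.

A pure strategy selects an exit on each path, namely the first one it prescribes.
Conversely, every selection of exits comes from a pure strategy. Suppose that the
way to a sequence $\sigma$ meets the paths $P_1,\dots,P_h$, and let $\sigma_r$ be
its last sequence on $P_r$. A pure strategy plays $\sigma$ exactly when its exit
on $P_r$ lies in $I_{\sigma_r}$ for every $r$.

For each path, build a binary tree of depth at most $\lambda$ whose leaves are its
exits, in order. Call the internal nodes \emph{coins}. Give every child of a coin
a price, and let a coin with children $v',v''$ choose $v'$ with probability
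$\pi_{v'}=p_{v'}/(p_{v'}+p_{v''})$. Independent descents from the roots select the
exits, and so define a strategy $x(p)$. Let $q_v(I)$ be the probability that a
descent from the node $v$ ends in $I$, and write $q_P$ when $v$ is the root of the
tree of $P$. Then $x_\sigma=\prod_{r}q_{P_r}(I_{\sigma_r})$. For a node $v$ in the
tree of $P_r$, define the conditional version
\[
x_\sigma^v:=q_v(I_{\sigma_r})\prod_{r'>r}q_{P_{r'}}(I_{\sigma_{r'}}).
\]
For a coin $v$ with children $v',v''$ we have
\begin{equation}\label{eq:coin}
x_\sigma^v=\pi_{v'}x_\sigma^{v'}+\pi_{v''}x_\sigma^{v''}.
\end{equation}

A coin is \emph{split} by $I$ if it has exits below it both inside and outside
$I$. Let $C(\sigma)$ consist, for all $r$, of the coins of $P_r$ that are split by
$I_{\sigma_r}$. A coin at depth $d\ge0$ in the tree of a level-$r$ path has
\emph{rank} $(r-1)\lambda+d+1\le\lambda^2$.

\begin{lemma}\label{le:local}
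The set $C(\sigma)$ has at most one coin of each rank. If it contains a coin of
the path $P$, it contains that coin's ancestors and all of $C(\pa(P))$. Each of
$x_\sigma$ and $x_\sigma^v$ is either zero or a positive expression of degree at
most $2\lambda^2$ and size $O(\lambda^2)$ in the prices of the children of coins
in $C(\sigma)$.
\end{lemma}
\begin{proof}
The coins split by a singleton are the ancestors of that exit. The coins split by
a proper suffix are the common ancestors of its first exit and the preceding exit.
In both cases they form a downward path from the root. Together with
$\sigma_r=\pa(P_{r+1})$, this gives the first two claims. If $v$ is not split,
then $q_v(I)$ is the constant $0$ or $1$. Otherwise
$q_v(I)=\pi_{v'}q_{v'}(I)+\pi_{v''}q_{v''}(I)$, and at most one child is split.
Each split coin thus adds at most $2$ to the degree and $O(1)$ to the size.
\end{proof}

The next lemma replaces the regret decomposition of CFR. Fix a pure strategy
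$\hat x$. A coin $v$ of the path $P$ is \emph{active} if $\hat x$ plays $\pa(P)$
and the exit of $\hat x$ on $P$ lies below $v$. Let $\hat v$ be the child of $v$
that leads to this exit. Let $x^{(r)}$ be the strategy obtained from $x(p)$ by
forcing every active coin $v$ of rank at most $r$ to choose $\hat v$.

\begin{lemma}\label{le:hybrid}
We have $x^{(0)}=x(p)$ and $x^{(\lambda^2)}=\hat x$. If $C(\sigma)$ contains an
active coin $v$ of rank $r$, then $x_\sigma^{(r-1)}=x_\sigma^v$ and
$x_\sigma^{(r)}=x_\sigma^{\hat v}$. Otherwise $x_\sigma^{(r)}=x_\sigma^{(r-1)}$.
\end{lemma}
\begin{proof}
When all active coins are forced, every path reached by $\hat x$ takes the exit of
$\hat x$. The resulting strategy is therefore $\hat x$.

Suppose that $v\in C(\sigma)$ is active and has rank $r$. Since $\hat x$ reaches
the path of $v$, it also reaches the earlier paths on the way to $\sigma$, and its
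exits there lie in the required sets. These exits are forced in $x^{(r-1)}$, so
the corresponding factors equal $1$. On the path of $v$, the descent is forced as
far as $v$ in $x^{(r-1)}$ and as far as $\hat v$ in $x^{(r)}$. Nothing is forced
on later paths. This proves the second claim. The third holds because $x_\sigma$
depends only on the coins in $C(\sigma)$.
\end{proof}

\section{Regret systems in nearly linear time}\label{sec:main}

Our main technical result says that the horizon $T$ enters both the error and the
cost of Algorithm~1 only through its logarithm.

\begin{theorem}\label{th:main}
For a regret system of order $D$, Algorithm~1 produces positive price vectors
$p^1,\dots,p^T$ such that
\begin{equation}\label{eq:main}
\sum_\alpha\Big[\sum_{t=1}^TG_\alpha(p^t)-\theta\sum_{t=1}^TM_\alpha(p^t)\Big]_+
\le B:=2^{18}|E|D^5L^4 .
\end{equation}
The total number of epochs is $O(|E|D^7L^4/\theta)$. The work per epoch is one
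evaluation of a term and its gradient, plus $O(DL+\log|E|)$ operations. The state
of the algorithm consists of $O(|E|DL)$ numbers.
\end{theorem}

\subsection{Preliminary results for the proof of the main theorem}

Positive expressions are smooth in logarithmic coordinates. The following lemma is
proved in Appendix~\ref{app:smooth}.

\begin{lemma}\label{le:smooth}
Let $f$ or $-f$ be a positive expression of degree at most $D$, viewed as a
function of $\xi$. If $\|h\|_\infty\le\rho\le1/(4D)$, then
$|f(\xi+h)|\ge e^{-1/4}|f(\xi)|$, and
\[
|\langle\nabla f(\xi),h\rangle|\le D\rho\,|f(\xi)|,\qquad
|f(\xi+h)-f(\xi)-\langle\nabla f(\xi),h\rangle|\le2D^2\rho^2|f(\xi)| .
\]
\end{lemma}

The next lemma explains the choice of the damping term.

\begin{lemma}\label{le:dyadic}
Let $\ell_0,\dots,\ell_K$ be real numbers with $K<2^L$. Put $d_0=0$ and define
$d_n$ as in~\eqref{eq:tick}. Then
\[
\sum_{n=1}^Kd_n(\ell_n-\ell_{n-1})\ge\frac{\var{\ell}^2}{4L},
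\qquad \var{d}\le2L\var{\ell}.
\]
\end{lemma}
\begin{proof}
A \emph{block} is an interval $(j2^r,(j+1)2^r]\subseteq(0,K]$ with $0\le r<L$. Let
$\mathcal E$ be the sum of $(\ell_b-\ell_a)^2$ over all blocks $(a,b]$. For any
$a<b$,
\[
\sum_{n\in(a,b]}(\ell_n-\ell_a)(\ell_n-\ell_{n-1})
=\frac12(\ell_b-\ell_a)^2+\frac12\sum_{n\in(a,b]}(\ell_n-\ell_{n-1})^2 .
\]
For each $r$, apply this identity to the blocks of length $2^r$ and to the
incomplete interval at the end, if there is one. On each of these intervals
$n(r)=a$. Summing over $r$ gives
$\sum_nd_n(\ell_n-\ell_{n-1})\ge\mathcal E/2$.

Every subinterval of $(0,K]$ is a disjoint union of blocks, with at most two of
each length. Disjoint subintervals use different blocks. The Cauchy--Schwarz
inequality therefore gives $\var{\ell}^2\le2L\mathcal E$, which proves the first
claim. For the second, set $0(r)=0$. Each map $n\mapsto n(r)$ is nondecreasing, so
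$d$ is a sum of $2L$ sequences of 2-variation at most $\var{\ell}$.
\end{proof}

Finally, prices change little within an epoch.

\begin{lemma}\label{le:stable}
Every tick satisfies
\begin{equation}\label{eq:tickbounds}
|\ell_n-\ell_{n-1}|\le\kappa,\qquad -\ln T\le\ell_n\le0,\qquad
|\gamma d_n|\le\kappa .
\end{equation}
For every epoch $(a,b]$ of a term $e$, every $t\in(a,b]$ and every
$\alpha\in S_e$,
\begin{equation}\label{eq:drift}
|\xi_\alpha^t-\xi_\alpha^a|\le7\kappa .
\end{equation}
Moreover, with $\rho=\|\xi^t-\xi^a\|_e$ and with $c$ the correction of the epoch,
\begin{gather}
0\le\tilde f_e^t-f_e^t\le4D^2\rho^2|f_e^a|,\qquad
|\tilde f_e^t-f_e^a|\le\tfrac32D\rho\,|f_e^a|\le\tfrac38|f_e^a|,
\label{eq:model}\\
(b-a)\,p^a_{o(e)}|f_e^a|\le3,\qquad p^a_{o(e)}|c|\le\tfrac98 .
\label{eq:mass}
\end{gather}
\end{lemma}
\begin{proof}
The last two displays follow from the first two. Indeed,~\eqref{eq:drift} gives
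$\rho\le7\kappa\sqrt D\le1/(4D)$, so Lemma~\ref{le:smooth}
yields~\eqref{eq:model}. By~\eqref{eq:tickbounds}, prices lie in $(0,1+\kappa]$.
Hence~\eqref{eq:deadline} gives
$(b-a)p^a_{o(e)}|f_e^a|\le1+p^a_{o(e)}|f_e^a|\le3$ for any $b$ up to the deadline.
The bound on $c$ then follows from~\eqref{eq:model}.

We prove~\eqref{eq:tickbounds} and~\eqref{eq:drift} by induction over the ticks,
in the order in which they are executed. Consider tick $n$ of $\alpha$. By
induction, all claims hold for all finished epochs.

Let $e$ be owned by $\alpha$, with current epoch starting at $a$. Then
$a\le t_{n-1}$. Put $p=p_\alpha^{t_{n-1}}$. The stale values that $e$ books in
$(t_{n-1},t_n]$ have total size at most $3/p_\alpha^a\le3e^{7\kappa}/p$. A
correction is booked in this interval only if the previous epoch ended at
$t_{n-1}$, and then its size is at most $\frac98e^{7\kappa}/p$. Since
$1/p\le s_{n-1}/(1-\kappa)$ and $\kappa\le1/32$, the total is at most $6s_{n-1}$.
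The account owns at most $w_\alpha$ terms. Hence
$|s_n-s_{n-1}|\le6\eta s_{n-1}$, and $|\ell_n-\ell_{n-1}|\le7\eta\le\kappa$.

By~\eqref{eq:model}, the bookings of one term up to now have total size at most
$\frac{11}8\cdot\frac32T\le3T$. Thus $1\le s_n\le1+3\eta T\le T$. It follows that
$|d_n|\le L\ln T\le L^2$, which completes~\eqref{eq:tickbounds}.

Now let $e$ be any term with $\alpha\in S_e$ and current epoch starting at $a$.
The account ticked at $a$. It raised no alarm strictly between $a$ and $t_n$,
since that would have ended the epoch. So its values of $\ell$ at $a$ and at
$t_{n-1}$ are within $\kappa$ of the same anchor, and $\ell_n$ is within $3\kappa$
of the value at $a$. At every tick $\xi_\alpha=\ell+\ln(1+\gamma d)$, and
$|\ln(1+\gamma d)|\le2\kappa$. This gives~\eqref{eq:drift} for the rounds priced
by this tick.
\end{proof}

\subsection{Proof of the main theorem}

We estimate the total value of the bookings,
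\[
\Phi:=\sum_{t=1}^T\sum_{e}p^t_{o(e)}\hat f_e^t ,
\]
from below account by account, and from above term by term.

Write $\ell_\alpha$ for the sequence $(\ell_n)$ of account $\alpha$. The
\emph{overflow} of a tick is
$\omega_n:=s_n-s_{n-1}+\eta\Delta_n/w_\alpha\ge0$. It is nonzero only if $s_n=1$.
Let $\Omega_\alpha$ be the total overflow of $\alpha$.

\begin{lemma}\label{le:account}
For every account $\alpha$,
\[
\eta\sum_t\sum_{e:\,o(e)=\alpha}p_\alpha^t\hat f_e^t\ \ge\
w_\alpha\Big(\frac{\gamma}{4L}\var{\ell_\alpha}^2+\frac{\Omega_\alpha}2-\ln T\Big).
\]
\end{lemma}
\begin{proof}
The left side equals $\eta\sum_np_\alpha^{t_n}\Delta_n$. Using $y-1\ge\ln y$ and
$1+\gamma d_n\ge1/2$, we get
\[
\frac{\eta\,p_\alpha^{t_n}\Delta_n}{w_\alpha}
=(1+\gamma d_n)\Big(\frac{s_{n-1}}{s_n}-1+\omega_n\Big)
\ge(1+\gamma d_n)(\ell_n-\ell_{n-1})+\frac{\omega_n}2 .
\]
Sum over $n$. The increments of $\ell$ add up to at least $-\ln T$.
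Lemma~\ref{le:dyadic} applies because there are at most $T<2^L$ ticks after
round~$0$.
\end{proof}

\begin{lemma}\label{le:term}
For every term $e$,
\[
\sum_tp^t_{o(e)}(\hat f_e^t-f_e^t)\le2+172D^2\sum_{\alpha\in S_e}\var{\ell_\alpha}^2 .
\]
\end{lemma}
\begin{proof}
The function $\ln(1+y)$ is $2$-Lipschitz for $|y|\le1/2$. By
Lemma~\ref{le:dyadic},
\[
\var{\xi_\alpha}\le(1+4\gamma L)\var{\ell_\alpha}\le2\var{\ell_\alpha}.
\]
Let $J_r=(a_r,b_r]$, $r=1,\dots,R$, be the epochs of $e$, with corrections $c_r$.
Put $\rho_r=\max_{t\in J_r}\|\xi^t-\xi^{a_r}\|_e$ and $\rho_{R+1}=0$. The epochs
are disjoint, so
\begin{equation}\label{eq:osc}
\sum_r\rho_r^2\le\sum_{\alpha\in S_e}\var{\xi_\alpha}^2
\le4\sum_{\alpha\in S_e}\var{\ell_\alpha}^2 .
\end{equation}

Drop the subscripts $e$ and $o(e)$, and set $p^{T+1}=p^T$. For $r<R$ the
correction $c_r$ is booked in round $b_r+1$, and $c_R$ is never booked. Therefore
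\[
\sum_tp^t(\hat f^t-f^t)=\sum_r\sum_{t\in J_r}
\Big[p^t(\tilde f^t-f^t)+(p^{b_r+1}-p^t)(\tilde f^t-f^{a_r})\Big]-p^Tc_R .
\]
Both products in the bracket are of second order. By~\eqref{eq:drift}, we have
$p^t\le\frac43p^{a_r}$ for $t\in J_r$, and $p^{b_r+1}\le2p^{a_r}$.
By~\eqref{eq:model} and~\eqref{eq:mass}, the first product sums over $J_r$ to at
most $16D^2\rho_r^2$. The logarithms of $p^{b_r+1}$ and $p^t$ differ by at most
$2\rho_r+\rho_{r+1}$, so
\[
|p^{b_r+1}-p^t|\le2p^{a_r}(2\rho_r+\rho_{r+1}).
\]
The second product thus sums over $J_r$ to at most
$9D\rho_r(2\rho_r+\rho_{r+1})$. Also $p^T|c_R|\le\frac43\cdot\frac98\le2$. The
total is at most $2+43D^2\sum_r\rho_r^2$, and~\eqref{eq:osc} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Define
\[
V=\sum_t\sum_ep^t_{o(e)}|g_e(p^t)|,\qquad
Q=\sum_\alpha w_\alpha\var{\ell_\alpha}^2 .
\]
Condition~\eqref{eq:blackwell} gives
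$\sum_t\sum_ep^t_{o(e)}f_e^t\le-\theta V$. Each account $\alpha$ lies in
$w_\alpha$ scopes, so Lemmas~\ref{le:account} and~\ref{le:term} yield
\[
\frac{\gamma Q}{4L}+\frac12\sum_\alpha w_\alpha\Omega_\alpha-W\ln T
\ \le\ \eta\Phi\ \le\ \eta\big(-\theta V+2|E|+172D^2Q\big).
\]
Our parameters satisfy $172\eta D^2\le\gamma/(8L)$ and $\ln T+2\eta\le L$. Hence
\begin{equation}\label{eq:master}
\eta\theta V+\frac{\gamma Q}{8L}+\frac12\sum_\alpha w_\alpha\Omega_\alpha\le WL .
\end{equation}
All three summands on the left are nonnegative, and we use each of them once.

\emph{Accuracy.} Fix $\alpha$, and let $s$ be its final slack. By the definition
of overflow, its bookings add up to $(w_\alpha/\eta)(1-s+\Omega_\alpha)$.
By~\eqref{eq:model}, every term that it owns satisfies
\[
\sum_tf_e^t\le\sum_t\tilde f_e^t=\sum_t\hat f_e^t+c_R,
\]
where $c_R$ is the last correction of the term. By~\eqref{eq:drift}
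and~\eqref{eq:mass}, $|c_R|\le\frac32/p_\alpha^T\le2s$. Since $2\le1/\eta$,
\[
\sum_t\big(G_\alpha(p^t)-\theta M_\alpha(p^t)\big)
\le\frac{w_\alpha}\eta(1-s+\Omega_\alpha)+2w_\alpha s
\le\frac{w_\alpha}\eta(1+\Omega_\alpha).
\]
By~\eqref{eq:master}, the right sides add up to at most $3WL/\eta\le B$.

\emph{Number of epochs.} An epoch ends at $T$, or at an earlier deadline, or
because of an alarm. There are $|E|$ epochs of the first kind.

An epoch of the second kind has $(b-a)p^a_{o(e)}|f_e^a|\ge1$. Throughout it, the
price of the owner is at least $e^{-1/4}p^a_{o(e)}$, and
$|g_e|\ge\frac23e^{-1/4}|f_e^a|$ by Lemma~\ref{le:smooth}. It therefore
contributes at least $1/3$ to $V$. There are at most
$3V\le3WL/(\eta\theta)=O(WD^4L^4/\theta)$ such epochs.

Consecutive anchors differ by more than $\kappa$, so $\alpha$ raises at most
$\var{\ell_\alpha}^2/\kappa^2$ alarms. Each of them ends at most $w_\alpha$
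epochs. There are thus at most
$Q/\kappa^2\le8WL^2/(\gamma\kappa^2)=O(WD^6L^4)$ epochs of the third kind. The
claimed total follows from $W\le D|E|$.

\emph{Implementation.} Deadlines are kept in a priority queue, so rounds without a
deadline cost nothing. Each account stores the sum of the stale values of its
terms and the sum of their pending corrections. These change only in rounds in
which the account ticks, so $\Delta_n$ takes $O(1)$ operations. The account also
stores the $L$ values $\ell_{n(r)}$, and the sums of $\xi_\alpha^t$ and
$(\xi_\alpha^t)^2$ over all rounds priced so far. A tick takes $O(L)$ operations.
A term records these two sums for its scope when an epoch starts, and obtains its
correction from them in $O(D)$ operations. Every tick and every marking can be
charged to an epoch that ends in the same round, with $O(D)$ charges per epoch.
\end{proof}

\section{Asynchronous updates for extensive-form game solving}\label{sec:efg}

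We now turn games into regret systems. Mixtures are represented by the output of
Algorithm~1. To sample from one, we draw $t$, look up the prices $p^t$ by binary
search, and draw from the strategies that they define.

\begin{theorem}\label{th:cce}
Consider a $k$-player EFG with perfect recall and $N$ nodes, in which the payoffs
of each player lie either all in $[0,1]$ or all in $[-1,0]$. Let
$\e,\delta\in(0,1]$. A deterministic algorithm using
\[
\frac{N\cdot\poly(k,\log(N/\delta))}{\e}
\]
operations computes a mixture in which no player $i$ gains more than
$\e|U_i|+\delta$ by switching to a fixed strategy. Here $U_i$ is the expected
payoff of $i$ under the mixture.
\end{theorem}

For arbitrary payoffs in $[-1,1]$, replace $u_i$ by $(1+u_i)/2$ and use $\e/4$ for
both parameters. This gives an $\e$-CCE.

\begin{proof}
Parametrize all treeplexes as in Section~\ref{sec:treeplexes}. The accounts are
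the children of the coins. For every leaf $z$, player $i$, coin
$v\in C(\sigma_i(z))$ and child $v'$ of $v$, create the two terms
\[
A_{i,z}(x)\,x^{v'}_{\sigma_i(z)}\qquad\text{and}\qquad
-A_{i,z}(x)\,x^{v}_{\sigma_i(z)},
\]
where $x=x(p)$. Both are owned by $v'$. Their scope consists of the children of
all coins in $\bigcup_{i'}C(\sigma_{i'}(z))$. Discard terms that vanish
identically. Identity~\eqref{eq:coin} gives~\eqref{eq:blackwell} with equality. By
Lemma~\ref{le:local}, this is a regret system with $D=2k\lambda^2$ and
$|E|\le4k\lambda^2N$. A term and its gradient can be evaluated in $\poly(D)$
operations.

Run Algorithm~1 with $\theta=\e/(6\lambda^2)$, and with $T=\poly(Nk/\delta)$ large
enough that $B/T\le\delta/2$. Theorem~\ref{th:main} gives the operation count. The
output is the mixture of the profiles $x^t=x(p^t)$.

Fix a player $i$ and a pure strategy $\hat x$. Let $Y_r$ be the average payoff of
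$i$ when, in every round, $i$ alone switches to the strategy $x^{(r)}$ of
Lemma~\ref{le:hybrid}. Then $Y_0=U_i$, and $Y_{\lambda^2}$ is the payoff from
deviating to $\hat x$. Let $\mathcal B_r$ be the set of accounts $\hat v$ for
active coins $v$ of rank $r$. By~\eqref{eq:payoff} and Lemmas~\ref{le:local}
and~\ref{le:hybrid},
\[
\frac1T\sum_t\sum_{\alpha\in\mathcal B_r}G_\alpha(p^t)=Y_r-Y_{r-1},\qquad
\frac1T\sum_t\sum_{\alpha\in\mathcal B_r}M_\alpha(p^t)\le|Y_r|+|Y_{r-1}| .
\]
The inequality uses that all payoffs of $i$ have the same sign. The sets
$\mathcal B_r$ are disjoint, so~\eqref{eq:main} gives numbers $\beta_r\ge0$ with
\[
Y_r-Y_{r-1}\le\theta\big(|Y_r|+|Y_{r-1}|\big)+\beta_r,\qquad
\sum_r\beta_r\le\delta/2 .
\]
Let $q=(1+\theta)/(1-\theta)\le e^{3\theta}$, so that $q^{\lambda^2}\le1+\e$. For
nonnegative payoffs we get $Y_r\le q(Y_{r-1}+\beta_r)$, and hence
$Y_{\lambda^2}\le(1+\e)Y_0+\delta$. For nonpositive payoffs we get
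$Y_r\le Y_{r-1}/q+\beta_r$, and hence $Y_{\lambda^2}\le(1-\e)Y_0+\delta$.
\end{proof}

\begin{remark}
The proof uses $k$ only as a bound on the number of players who move on a single
root-to-leaf path. For example, a polymatrix game is an EFG in which chance
selects an edge. It has $k=2$ in this sense, however many players there are.
\end{remark}

\begin{theorem}\label{th:nash}
Consider a two-player zero-sum EFG with perfect recall, $N$ nodes, and payoffs to
the maximizer in $[0,1]$. For $\e,\delta\in(0,1]$, a deterministic algorithm
computes explicit sequence-form strategies with
\[
\e_{\rm sad}(\bar x,\bar y)\le\e\Opt+\delta .
\]
It uses $N\poly(\log(N/\delta))/\e$ operations and stores
$N\poly(\log(N/\delta))$ numbers.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{th:cce} with $\e/4$ and $\delta/4$. Let $\bar x,\bar y$ be the
average strategies, and let $U$ be the average payoff of the maximizer. Then
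\[
\max_y\langle\bar x,Ay\rangle\le(1+\tfrac\e4)U+\tfrac\delta4,\qquad
\Opt\ge\min_x\langle x,A\bar y\rangle\ge(1-\tfrac\e4)U-\tfrac\delta4 .
\]
So $U\le\frac43(\Opt+\frac\delta4)$, and the residual is at most
$\frac\e2U+\frac\delta2\le\e\Opt+\delta$.

It remains to compute the averages without visiting all $T$ rounds. For a node $v$
in the tree of a path $P$, let
\[
R_v(t)=\sum_{t'=1}^{t}x^{t'}_{\pa(P)}\cdot
\Pr[\text{the descent in round }t'\text{ visits }v].
\]
The two children of a coin $v$ lie in the same scopes, so they tick together. If
they tick at $t$ and previously ticked at $t^-$, then each child $v'$ satisfies
\[
R_{v'}(t)=R_{v'}(t^-)+\pi_{v'}^t\big(R_v(t)-R_v(t^-)\big).
\]
By Lemma~\ref{le:local}, the children of the ancestors of $v$ and of the coins in
$C(\pa(P))$ tick in round $t$ as well. If we process these coins in order of rank,
$R_v(t)$ is available when it is needed. For a nonroot it has just been computed.
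For the root of a level-one path it equals $t$. For any other root it is the sum
of $R_{v''}(t)$ over the $O(\lambda)$ maximal nodes $v''$ whose exits all lie in
$I_{\pa(P)}$, and these are children of coins in $C(\pa(P))$.

In round $T$ we process all coins. Then $T\bar x_\sigma$ is the sum of $R_v(T)$
over the exits $v\in I_\sigma$, and suffix sums give all of these values. The same
applies to $\bar y$. The list of ticks need not be stored.
\end{proof}

\begin{theorem}\label{th:efce}
Consider an EFG with perfect recall, $N$ nodes, any number of players, and payoffs
in $[-1,1]$. Suppose that every root-to-leaf path has at most $H$ player moves and
every information set has at most $m$ actions. For $\e\in(0,1]$, a deterministic
algorithm computes an $\e$-EFCE in $N\poly(H,m,\log(N/\e))/\e$ operations.
\end{theorem}

The proof is in Appendix~\ref{app:efce}. Chance nodes may have any number of
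outcomes.

\subsection{Improvements in extensive-form game running time}

Consider the tree of Example~1 in~\cite{KWKS}, where two players alternate and
each chooses $d$ times among $b$ actions, with $b$ fixed. To make the information
imperfect, first deal each player a private card from a deck of fixed size. Then
$N=\Theta(b^{2d})$. Both $\ln|\mathcal V|$ and the largest $\ell_1$ norm $M$ of a
strategy are $\Theta(\sqrt N)$. With $\Theta(N)$ operations per traversal, the
guarantees compare as follows, up to logarithmic factors.

\begin{center}
\begin{tabular}{llll}
\hline
Method & General bound & This tree & Deterministic\\
\hline
Weighted dilated entropy~\cite{KWKS} & $N\,2^dM^2/\e$ & $2^dN^2/\e$ & yes\\
Dilated global entropy~\cite{FKS21} & $NM^2/\e$ & $N^2/\e$ & yes\\
Unweighted dilated entropy~\cite{FLLK,FKF} & $N\ln|\mathcal V|/\e$ & $N^{3/2}/\e$ & yes\\
Balanced sampling~\cite{BJMY,Fiegel} & $N\poly(H)/\e^2$ episodes & $N/\e^2$ & no\\
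Theorems~\ref{th:cce} and~\ref{th:nash} & $N/\e$ & $N/\e$ & yes\\
\hline
\end{tabular}
\end{center}

The sampling bounds depend on the number of sequences, which can be much smaller
than $N$ in other games. They remain better in such games at low accuracy. In the
worst case our dependence on $N$ is optimal up to logarithms, since a single
player choosing among $N-1$ leaves must search for the good one.

Our results are consistent with the lower bounds of~\cite{FKF,SFRJF}. Those bounds
count rounds of online play against an adversary. Algorithm~1 is a centralized
method that uses many rounds and does almost no work in most of them.

\section{Conclusions}\label{sec:conclusions}

We have shown that zero-sum Nash equilibria, and coarse correlated equilibria with
a fixed number of players, can be computed deterministically in $\tilde O(N/\e)$
operations in every perfect-recall EFG. The same holds for EFCE when the depth and
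the action sets are polylogarithmic. Thus the polynomial factor left by the best
DGFs is not part of the inherent cost of these problems.

The results are asymptotic. Our constants and logarithmic exponents are large, we
have not analyzed finite-precision arithmetic, and we report no experiments.
Whether a tuned version can compete with modern CFR variants is open. We also do
not know whether the dependence on $H$ and $m$ in Theorem~\ref{th:efce} is
necessary, or whether the factor $1/\e$ can be improved while the dependence on
$N$ stays nearly linear.

\appendix
\section{Omitted proofs}

\subsection{Proof of Lemma~\ref{le:smooth}}\label{app:smooth}
\begin{proof}
We may assume $f>0$. Fix a real point $\xi$ and a real direction $h_0$ with
$\|h_0\|_\infty\le1$. Substitute $p=\exp(\xi+\zeta h_0)$ for complex $\zeta$ with
$|\operatorname{Im}\zeta|<\pi/(2D)$.

By induction, every subexpression of degree $D'\le D$ is holomorphic and nonzero
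on this strip, and its argument is at most $D'|\operatorname{Im}\zeta|$ in
absolute value. This is clear for constants and variables. For products and
quotients the bounds on the arguments add. For sums we use that a sector of
half-angle less than $\pi/2$, with its apex removed, is closed under addition.

Hence $\psi(\zeta)=\ln f(\xi+\zeta h_0)$ is holomorphic on the strip. It has a
series $\sum_na_n\zeta^n$ with real coefficients, and
\[
\Big|\sum_{n\ge1}a_nD^{-n}\sin n\varphi\Big|
=\big|\operatorname{Im}\psi(e^{\mathrm i\varphi}/D)\big|\le|\sin\varphi| .
\]
Taking Fourier coefficients gives
$|a_n|D^{-n}\le\frac1\pi\int_0^{2\pi}|\sin\varphi\sin n\varphi|\,d\varphi\le1$.
Thus $|\psi'(0)|\le D$ and $|\psi''(0)|\le2D^2$, at every real point $\xi$.

Now let $F(y)=f(\xi+yh)$ for $y\in[0,1]$. The bounds above give
$|F'|\le D\rho F$ and $|F''|\le3D^2\rho^2F$. The first implies
$e^{-1/4}\le F(y)/F(0)\le e^{1/4}$. By the second, the Taylor remainder is at most
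$\frac32e^{1/4}D^2\rho^2F(0)\le2D^2\rho^2F(0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:efce}}\label{app:efce}

We use the Markov chain tree theorem~\cite{AT} in the following form. In a finite
irreducible chain with transition rates $K_{ab}$, the stationary probability of a
state $b$ is proportional to the sum, over all spanning trees directed toward $b$,
of the product of the rates on the edges of the tree.

\begin{proof}
We describe the construction for one player $i$, and write $A_z=A_{i,z}(x)$ and
$\sigma(z)=\sigma_i(z)$. The regret system is the union over all players.

\emph{Accounts.} A \emph{trigger} is a nonempty sequence $\tau$, and $j(\tau)$ is
its information set. There is an account for each trigger $\tau$. There is also an
account $(\tau,j,b)$ for each $j\succeq j(\tau)$ and each action $b$ at $j$.

Choosing $b$ at $j$ with probability proportional to $p_{\tau,j,b}$ defines a
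continuation strategy from $j(\tau)$. For $\sigma\succeq j\succeq j(\tau)$, let
$y^\tau_{\sigma|j}$ be the product of these probabilities over the actions of
$\sigma$ from $j$ onward. Let $y^\tau_{\sigma|jb}$ be the same product when the
action at $j$ is forced to be $b$. Put $y^\tau_\sigma=y^\tau_{\sigma|j(\tau)}$ if
$\sigma\succeq j(\tau)$, and $y^\tau_\sigma=0$ otherwise. Each of these quantities
is zero or a positive expression of degree at most $2H$.

\emph{Strategies.} As in~\cite{FCMG}, we choose $x=x(p)$ in the treeplex so that
\begin{equation}\label{eq:fixed}
\sum_\tau p_\tau x_\tau y^\tau_\sigma=x_\sigma\sum_{\tau\preceq\sigma}p_\tau
\qquad\text{for every sequence }\sigma .
\end{equation}
We solve these equations from the top down. At an information set $j$, put
\[
K_{ab}=p_{ja}\,y^{ja}_{jb}\quad(a\ne b),\qquad
\Lambda=\sum_{\tau\preceq\pa(j)}p_\tau,\qquad
\iota_b=\sum_{\tau:\,j(\tau)\prec j}p_\tau x_\tau y^\tau_{jb}.
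\]
For $\sigma=jb$, equation~\eqref{eq:fixed} reads
\begin{equation}\label{eq:balance}
\Big(\Lambda+\sum_{a\ne b}K_{ba}\Big)x_{jb}=\iota_b+\sum_{a\ne b}K_{ab}x_{ja}.
\end{equation}
If $\pa(j)=\emptyset$, then $\Lambda=\iota_b=0$, and we take the stationary
distribution of the rates $K$. Otherwise add a state $*$, with rate $\Lambda$ from
each $b$ to $*$ and rate $\iota_b$ from $*$ to $b$. If $\nu$ is the stationary
distribution of this chain, then $x_{jb}=\nu_b/\nu_*>0$
solves~\eqref{eq:balance}. Summing~\eqref{eq:balance} over $b$ and
using~\eqref{eq:fixed} for $\pa(j)$ gives
\[
\Lambda\sum_bx_{jb}=\sum_b\iota_b
=\sum_\tau p_\tau x_\tau y^\tau_{\pa(j)}=\Lambda x_{\pa(j)} .
\]
So $x$ lies in the treeplex.

The tree theorem writes $x_{jb}$ as a positive expression. The rates $K_{ab}$ and
$\Lambda$ have degree at most $3$. If $\pa(j)=\emptyset$, the degree of $x_{jb}$
is therefore at most $6m$. Otherwise, a tree directed toward $b$ contains exactly
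one rate $\iota_a$, and a tree directed toward $*$ contains none. So the degree of
$x_{jb}$ exceeds the largest degree at earlier information sets by at most
\[
(1+2H)+3(m-1)+3m\le2H+6m .
\]
Hence a sequence of $n$ moves has degree at most $n(2H+6m)$.

\emph{Terms.} Define
\begin{align*}
G_\tau&=\sum_{z:\,\sigma(z)\succeq j(\tau)}A_z
\big(x_\tau y^\tau_{\sigma(z)}-\mathbf 1[\tau\preceq\sigma(z)]\,x_{\sigma(z)}\big),\\
G_{\tau,j,b}&=\sum_{z:\,\sigma(z)\succeq j}A_z
\big(x_\tau y^\tau_{\sigma(z)|jb}-x_\tau y^\tau_{\sigma(z)|j}\big).
\end{align*}
Each summand gives two terms, and zero terms are discarded.
Equation~\eqref{eq:fixed} gives $\sum_\tau p_\tau G_\tau=0$. The definition of
$y^\tau$ gives $\sum_bp_{\tau,j,b}G_{\tau,j,b}=0$.
Thus~\eqref{eq:blackwell} holds.

A term of the leaf $z$ depends only on accounts $\tau$ and $(\tau,j,b)$ whose
information sets lie on the path to $z$. There are $O(H^2m^2)$ of these over all
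players. We therefore have a regret system with $D=O(H^2m^2)$ and
$|E|=O(NH^2m^2)$. A term and its gradient are computed in $\poly(H,m)$ operations,
by solving and differentiating the linear systems~\eqref{eq:balance} along the
path. Run Algorithm~1 with $\theta=\e/(4H+4)$, and with $T=\poly(N/\e)$ such that
$B/T\le\e/2$. The operation count follows from Theorem~\ref{th:main}.

\emph{Deviations.} By perfect recall, a player who has obeyed so far can infer all
earlier recommendations from the current information set. A deterministic policy
is therefore described by a set $\mathcal T$ of pairwise incomparable triggers,
and a pure continuation $\hat y^\tau$ from $j(\tau)$ for each
$\tau\in\mathcal T$. The player obeys until some $\tau\in\mathcal T$ is
recommended, and then follows $\hat y^\tau$. Let $\mathcal J_\tau$ be the set of
pairs $(j,b)$ that $\hat y^\tau$ reaches and plays. The gain in one round is
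\[
\sum_{\tau\in\mathcal T}\sum_zA_z
\big(x_\tau\hat y^\tau_{\sigma(z)}-\mathbf 1[\tau\preceq\sigma(z)]\,x_{\sigma(z)}\big)
=\sum_{\tau\in\mathcal T}\Big(G_\tau+\sum_{(j,b)\in\mathcal J_\tau}G_{\tau,j,b}\Big).
\]
Here we used the telescoping identity
\[
\hat y^\tau_\sigma-y^\tau_\sigma
=\sum_{(j,b)\in\mathcal J_\tau:\ j\preceq\sigma}
\big(y^\tau_{\sigma|jb}-y^\tau_{\sigma|j}\big).
\]

Let $r_j$ be the probability of reaching $j$ in this round if player $i$ plays
toward $j$. Then $M_\tau\le2x_\tau r_{j(\tau)}$ and
$M_{\tau,j,b}\le2x_\tau r_j$. The player moves at most $H$ times, so
$\sum_{(j,b)\in\mathcal J_\tau}r_j\le Hr_{j(\tau)}$. The numbers
$x_\tau r_{j(\tau)}$, $\tau\in\mathcal T$, are the probabilities of disjoint
events under obedient play, so they add up to at most $1$.

The gain is thus a sum of $G_\alpha$ over a fixed set of distinct accounts, whose
magnitudes $M_\alpha$ add up to at most $2(H+1)$ in every round.
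By~\eqref{eq:main}, the average gain is at most $2(H+1)\theta+B/T\le\e$.
\end{proof}

\end{document}
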